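\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\XX}{\mathbb X}
\newcommand{\KK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
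\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GSpin}{\operatorname{GSpin}}

\begin{document}

\title[Quaternions and the Hodge conjecture]{Quaternions and the Hodge conjecture for compact quotients of type IV domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C30, 11G18, 11F27}

\begin{abstract}
In this paper, we show that on every compact quotient of the $n$-dimensional domain of type IV, all cohomology of degree less than $n/2$ is algebraic. We also prove the Hodge and Tate conjectures, in codimension at most $n/3$ or at least $2n/3$, for the compact congruence quotients attached to skew-hermitian forms over quaternion algebras. These varieties have no special divisors.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

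In this paper, we prove cases of the Hodge and Tate conjectures for Shimura varieties on which a quaternion algebra prevents special divisors from existing.

Let $X_1$ and $X_2$ be Shimura curves attached to indefinite quaternion algebras $B_1$ and $B_2$ over $\Q$. When $B_1=B_2$, the surface $X_1\times X_2$ comes from the quadratic space $(B_1,\det)$, and its special divisors are the Hecke correspondences. Du and Yang \cite{DY} combine this fact with Kudla's matching principle to get identities between different quaternion algebras. When $B_1\ne B_2$, the surface comes instead from a skew-hermitian plane over a third quaternion algebra. The two curves can still be related by correspondences \cite{Ri}, but these are not Shimura subvarieties. The same dichotomy occurs in every even dimension, and one asks where the algebraic cycles come from in the second case.

Let $n\ge5$, let $N=n+2$, and let
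$$
\DD=\SO_0(n,2)/(\SO(n)\times\SO(2))
$$
be the domain of type IV. A \emph{compact quotient} is a manifold $X=\Gamma\backslash\DD$, where $\Gamma$ is any torsion free, discrete, cocompact group of holomorphic automorphisms. It is a projective variety of dimension $n$. We say that $H^{r,r}(X)$ is \emph{virtually generated by divisors} if there is a finite \'etale cover $p:X'\to X$ such that $p^*H^{r,r}(X)$ lies in the complex span of the products of $r$ divisor classes of $X'$. In that case, applying $p_*$ shows that $H^{r,r}(X)$ is spanned by classes of algebraic cycles. We will prove the following theorem in Section \ref{sect:spin}.

\begin{theorem}\label{theo1.1}
Let $X$ be any compact quotient of $\DD$, and let $i<n/2$. If $i$ is odd, then $H^i(X,\Q)=0$. If $i=2r$, then $H^i(X,\C)=H^{r,r}(X)$ is virtually generated by divisors. In particular, every class in $H^i(X,\Q)$ is algebraic.
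\end{theorem}

The assertions about Hodge types are due to Vogan and Zuckerman; the point is the existence of the cycles. For congruence quotients we can go further. Let $F$ be a totally real field with a fixed real place $\tau$, and let $V$ be one of the following.
\begin{enumerate}
\item[(I)] A quadratic space of dimension $N$ over $F$.
\item[(II)] A skew-hermitian space of rank $N/2$ over a quaternion division algebra $B/F$ which is split at all real places.
\end{enumerate}
We always assume that $H=\SO(V)$ is anisotropic over $F$, that $H(F_\tau)=\SO(n,2)$, and that $H$ is compact at the other real places. The next two results are proved in Section \ref{sect:orthogonal}.

\begin{theorem}\label{theo1.2}
Let $\Gamma\subset H(F)\cap\SO_0(n,2)$ be a torsion free congruence subgroup, and let $X=\Gamma\backslash\DD$. If $3r\le n$, then $H^{r,r}(X)$ is virtually generated by divisors.
\end{theorem}

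\begin{corollary}\label{cor1.3}
Let $X$ be any compact quotient and $4r<n$, or let $X$ be as in Theorem \ref{theo1.2} and $3r\le n$. Then the Hodge conjecture holds for $X$ in codimensions $r$ and $n-r$. So does the Tate conjecture, for every model of $X$ over a number field.
\end{corollary}

We remark that for congruence subgroups of $\SO(V)$ in case (I), the Hodge conjecture in this range is a theorem of Bergeron, Millson and Moeglin \cite{BMM1}, who span $H^{r,r}$ using special cycles. They point out that case (II) has too few totally geodesic cycles for their theorem to hold. They also suggest that its cohomology should still come from theta series, given a quaternionic version of \cite{GJS}. Such a version is provided by Yamana \cite{Ya1,Ya2}. What is new here is the algebraicity in case (II), and in both cases the treatment of lattices which are not congruence subgroups of $\SO(V)$.

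We follow \cite{BMM1} in passing from a pole of an $L$-function to a theta lift, and from there to the Kudla--Millson forms. There are two main differences. First, we use the values of theta series instead of their Fourier coefficients. These values are sums of products of $(1,1)$-classes, to which the Lefschetz $(1,1)$ theorem applies. That theorem was used to supplement special cycles on ball quotients in \cite{BMM2}. Theta lifts for quaternionic groups were used to construct cohomology by Li \cite{Li2}, and Hodge classes by Ichino and Prasanna \cite{IP}. Second, we obtain the pole from the Eichler--Shimura relation and the hard Lefschetz theorem, and not from Arthur packets. That Frobenius eigenvalues off the middle degree detect non-temperedness is a familiar principle. Here it also controls the central character of $\GSpin(V)$, which is what lets us treat every lattice.

Theorem \ref{theo1.1} does not use the trace formula. Theorem \ref{theo1.2} uses it only through Shin's weak transfer \cite{Sh}. Both use the Eichler--Shimura relation from the recent preprint \cite{DHKZ}. We prove nothing for $n/3<r<2n/3$.

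Section \ref{sect:prelim} collects the results that we quote. Section \ref{sect:local} contains two local results and a global criterion for theta series to generate $H^{r,r}$. We verify the criterion for spin groups in Section \ref{sect:spin}, and for orthogonal groups in Section \ref{sect:orthogonal}.

\section{Preliminaries and theta series}\label{sect:prelim}

Let $V$ be as in the introduction, and let $\A$ be the ring of adeles of $F$. Let $G=\GSpin(V)$, so that there is an exact sequence
$$
1\to\mathbb G_m\to G\to H\to1 .
$$
The spin norm $\nu:G\to\mathbb G_m$ has kernel $\Spin(V)$, and $\nu(z)=z^2$ for $z\in\mathbb G_m$. Central characters always refer to this $\mathbb G_m$. By Hilbert 90, automorphic forms on $G$ with trivial central character are the same as automorphic forms on $H$.

Let $\fh$ be the complexified Lie algebra of $H(F_\infty)$, and let
$$
\KK=\SO(n)\times\SO(2)\times\SO(N)^{[F:\Q]-1}\subset H(F_\infty).
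$$
The holomorphic and antiholomorphic tangent spaces $\fp^\pm$ are copies of $\C^n$, on which $\SO(2)$ acts with weight $\pm1$. We write $P^\pm(e)\in\fp^\pm$ for the element corresponding to $e\in\C^n$. Let $e_1,e_2,\dots\in\C^n$ be the standard isotropic weight vectors of positive weight; they are mutually orthogonal. For $1\le r<n/2$, let $\mu_r$ be the representation of $\KK$ which has highest weight $(2^r,0,\dots,0)$ on $\SO(n)$, with the entry $2$ repeated $r$ times, and is trivial on the other factors. It occurs once in $\wedge^r\fp^+\otimes\wedge^r\fp^-$, with highest weight vector
\begin{equation}\label{eq:hw}
v_r=\big(P^+(e_1)\wedge\dots\wedge P^+(e_r)\big)\otimes\big(P^-(e_1)\wedge\dots\wedge P^-(e_r)\big).
\end{equation}

Let $K_\infty$ be the preimage of $\KK$ in $G(F_\infty)$. For a small compact open subgroup $K\subset G(\A_f)$, put
$$
X_K=G(F)\backslash G(\A)/K_\infty K .
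$$
This is a smooth projective Shimura variety of abelian type with reflex field $\tau(F)$, and its components are compact quotients of $\DD$. Let
$$
\cH(G)=\varinjlim_K H^*(X_K,\C),
$$
and let $\cH(H)$ be the subalgebra fixed by the central subgroup $\A_f^\times$. The latter is the cohomology of the analogous tower for $H$. We write $\cH$ for either algebra. Let $L\in\cH^{1,1}$ be the canonical class, which is ample and $G(\A_f)$-invariant. All automorphic forms are taken to be invariant under the central subgroup $F_\infty^\times$, so central characters have finite order.

\begin{lemma}\label{lem:VZ}
(1) For any compact quotient $X$, one has $H^{p,q}(X)=0$ if $p\ne q$ and $p,q<n/2$. In particular, $H^2(X,\Q)$ is spanned by divisor classes.

(2) Let $1\le r<n/2$. There is an irreducible unitary $(\fh,\KK)$-module $A_r$ which contains $\mu_r$ once, and in which the $\SO(n)$-highest weight of every $\KK$-type has its first $r$ entries $\ge2$. If $\cA_r$ is the $A_r$-isotypic part of the space of automorphic forms, then the space of primitive harmonic $(r,r)$-forms is $\Hom_\KK(\mu_r,\cA_r)$.
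\end{lemma}

\begin{proof}
This is a special case of Matsushima's formula and \cite{VZ}. The cohomological modules $A_{\mathfrak q}$ are indexed by elements $(x_0;x_1\ge x_2\ge\cdots)$ of a compact Cartan subalgebra. Let $y$ run over the $n$ numbers $\pm x_i$ with $i\ge1$, together with $0$ if $n$ is odd. The cohomology of $A_{\mathfrak q}$ has types $(p+i,q+i)$ with $i\ge0$, where
$$
p=\#\{y:y+x_0>0\},\qquad q=\#\{y:y-x_0>0\}.
$$
If $x_0\ne0$, then $p$ or $q$ is at least $n/2$. If $x_0=0$, then $p=q$. This gives the first assertion of (1). The second follows from the Lefschetz $(1,1)$ theorem, since $n\ge5$.

For $x_0=0$ and $p<n/2$, the module depends only on $p$; call it $A_p$. Its lowest $\KK$-type is $\mu_p$, and its other highest weights are obtained by adding weights of $P^\pm(e_b)$ with $b\le p$. Its cohomology is that of a quadric of dimension $n-2p$, shifted by $(p,p)$. So below the middle degree its only primitive classes have type $(p,p)$. This gives (2).
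\end{proof}

Let $\pi$ be an irreducible space of automorphic forms on $G$. At an unramified place $v$, with residue field of order $q=q_v$, let $c(\pi_v)$ be the multiset of eigenvalues of the Satake parameter in the standard representation of the $L$-group. It has $N$ elements for even $n$ and $N-1$ for odd $n$. If $\pi$ has central character $\omega_\pi$, then $c(\pi_v)$ is stable under
\begin{equation}\label{eq:dual}
\alpha\longmapsto\omega_\pi(\varpi_v)\alpha^{-1}.
\end{equation}
For a Hecke character $\chi$ of finite order, write $\pi\otimes\chi$ for the twist by $\chi\circ\nu$. Twisting multiplies $c(\pi_v)$ by $\chi(\varpi_v)$, and $\omega_\pi$ by $\chi^2$. For a large finite set $S$ of places, put
$$
L^S(s,\pi)=\prod_{v\notin S}\ \prod_{\alpha\in c(\pi_v)}(1-\alpha q_v^{-s})^{-1}.
$$
A \emph{string} of length $d$ is a set
$$
c[d]=\{cq^{(d-1)/2},cq^{(d-3)/2},\dots,cq^{-(d-1)/2}\},\qquad c\in\C^\times.
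$$

Fix an odd prime $\ell$ and an isomorphism $\overline\Q_\ell\cong\C$. Then $\Gal(\bar F/F)$ acts on $\cH(G)$ through \'etale cohomology, and hence on the finite dimensional space
$$
R^i(\pi)=\Hom_{G(\A_f)}(\pi_f,\cH^i(G)).
$$
The relation conjectured by Blasius and Rogawski \cite{BR} is proved for Shimura varieties of abelian type by Daniels, van Hoften, Kim and Zhang \cite[\S1.4]{DHKZ}. In our case it reads as follows.

\begin{theorem}[Eichler--Shimura relation]\label{theo:ES}
For almost all $v$, the representation $R^i(\pi)$ is unramified at $v$, and every eigenvalue of geometric Frobenius on it lies in $q_v^{n/2}c(\pi_v)$.
\end{theorem}

With the opposite sign convention for canonical models, one replaces $\pi_f$ by its complex conjugate in the definition of $R^i(\pi)$. This affects nothing below.

We next recall theta series. Let $W$ be a symplectic plane over $F$ in case (I), and a hermitian line over $B$ in case (II). Then $V\otimes W$ is a symplectic space of dimension $2N$ over $F$. Choose a Lagrangian $F$-subspace $\XX$. The Weil representation gives an action $\omega$ of $H(\A)$ on the Schwartz space $S(\XX(\A))$, see \cite{Ku}. Its tensor powers act on $S(\XX(\A)^j)$, and
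$$
\theta(h,\varphi)=\sum_{x\in\XX(F)^j}\omega(h)\varphi(x)
$$
is a function on the compact space $[H]=H(F)\backslash H(\A)$. Clearly
\begin{equation}\label{eq:product}
\theta(h,\varphi_1\otimes\dots\otimes\varphi_j)=\theta(h,\varphi_1)\cdots\theta(h,\varphi_j).
\end{equation}
Let $G_j'$ be the isometry group of $W^j$. The metaplectic cover of $G'_j(\A)$ acts on $S(\XX(\A)^j)$ and commutes with $H(\A)$, and $\theta$ is invariant under $G'_j(F)$. In both cases $G_j'(F_\infty)=\Sp_{2j}(\R)^{[F:\Q]}$, and the real dual pairs are the usual orthogonal-symplectic ones. For an automorphic form $f$ on $H$, put
$$
I(\varphi,f)=\int_{[H]}\theta(h,\varphi)\overline{f(h)}\,dh .
$$

The following theorem comes from the doubling method and the regularized Siegel--Weil formula. In case (I) it is due to Kudla--Rallis, Moeglin and Ginzburg--Jiang--Soudry (\cite{KR}, \cite{Mo}, \cite[Theorem 1.1]{GJS}). In case (II) it is due to Yamana (\cite[\S9]{Ya2}, based on \cite{Ya1}).

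\begin{theorem}[Poles and theta lifts]\label{theo:pole}
Let $\pi$ be an irreducible space of automorphic forms on $H$. Then $L^S(s,\pi)$ is meromorphic. If it has a pole at a real point $s_0>1$, then $s_0=N/2-j$ for an integer $j\ge0$, and
$$
I(\varphi,\xi f)\ne0
$$
for some $\varphi\in S(\XX(\A)^j)$, some $f\in\pi$ and some automorphic character $\xi$ of $H(\A)$.
\end{theorem}

We allow $\xi$ only to make the statement independent of the choice of splitting. The references state that the theta lift to $G'_j$ is nonzero, for representations of the full isometry group and up to a sign character. To get our form, apply them to a constituent of the automorphic representation induced from $\pi$. The theta integral over the full group is an average of integrals $I(\varphi,f)$ with $f\in\pi$, so one of these is nonzero.

\section{Local results and a criterion}\label{sect:local}

Throughout this section, $1\le r<n/2$.

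\subsection{The case of a finite place}
Let $v$ be an odd place at which $H$ is the special orthogonal group of a self-dual quadratic lattice. Almost all places are of this kind, in case (II) as well as in case (I).

\begin{proposition}\label{prop3.1}
Let $\pi_v$ be an irreducible unramified unitary representation of $H(F_v)$ with $q^{n/2-r}\in c(\pi_v)$. Then
$$
c(\pi_v)=1[d_v]\sqcup c'_v,
$$
where $q^{n/2-r}\in1[d_v]$ and every element of $c'_v$ has absolute value at most $q^r$.
\end{proposition}

\begin{proof}
We use the following consequence of the classification of the unramified unitary dual of the split groups $\Sp_{2M}$ and $\SO_{2M+1}$ \cite{MT}.
\begin{enumerate}
\item[($*$)] The Satake multiset is a disjoint union of strings $c[d]$ with $|c|=1$, and of pairs of strings $c[d]\sqcup c^{-1}[d]$ with $1<|c|<q$.
\end{enumerate}
A pair with $c=\pm q^{1/2}$ equals $(\pm1)[d+1]\sqcup(\pm1)[d-1]$, and we always rewrite it this way. After that, a string containing an element of $q^{\frac12\Z}$ must have $c=1$.

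If $n$ is odd, ($*$) applies to $\pi_v$. If $n$ is even, choose an unramified unitary representation of the full orthogonal group containing $\pi_v$, and take its theta lift to $\Sp_{2M}$ for large $M$. The lift is nonzero and unitary \cite{Li1}. It is unramified, with Satake multiset
$$
\pm\big(c(\pi_v)\sqcup1[2M+1-N]\big)
$$
by \cite{Ra} and \cite[Chapter 5]{MVW}. So $c(\pi_v)\sqcup1[2M+1-N]$ satisfies ($*$). For large $M$ its element of largest absolute value is $q^{M-N/2}$, and the string containing that element must be $1[2M+1-N]$. Removing this string shows that $c(\pi_v)$ satisfies ($*$).

Now the string containing $q^{n/2-r}$ is $1[d_v]$ with $d_v\ge n+1-2r$. At most $2r+1$ elements remain. A remaining string with $|c|=1$ is therefore bounded by $q^r$. A remaining pair has $d\le r$, and is bounded by $q^{(r-1)/2+1}\le q^r$.
\end{proof}

\subsection{The case of the infinite places}
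Let $\cF_j\subset S(\XX(F_\infty)^j)$ be the dense subspace of vectors of the Fock model, and let $\fsp$ be the complexified Lie algebra of $G_j'(F_\infty)$. We recall the formulas of this model, see \cite{Ho,KM}.

The space $\cF_j$ is a polynomial ring. For each $1\le i\le j$, the variables are a vector $z_i$ of length $n$, two scalars $y_i^\pm$, and a vector $z_i^\sigma$ of length $N$ for each real place $\sigma\ne\tau$. The group $\KK$ acts linearly on the variables, and $y_i^\pm$ has weight $\pm1$ under $\SO(2)$. Write $z_i(e)=(z_i,e)$. Up to nonzero constants in front of the two sums, $P^\pm(e)$ acts by
\begin{equation}\label{eq:P}
\sum_i z_i(e)y_i^\pm+\sum_i\Big(\frac{\partial}{\partial z_i},e\Big)\frac{\partial}{\partial y_i^\mp}.
\end{equation}
Consider the $\KK$-invariant quadratic polynomials
\begin{equation}\label{eq:quadrics}
(z_i,z_l),\qquad(z_i^\sigma,z_l^\sigma),\qquad y_i^+y_l^-+y_l^+y_i^- .
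\end{equation}
For each polynomial $Q$ in this list, $\fsp$ contains an operator $Q+Q'$. Here $Q$ acts by multiplication, while $Q'$ commutes with $\KK$ and is zero or lowers the degree by $2$.

The Kudla--Millson form is the cocycle
$$
\varphi_{KM}\in\Hom_\KK(\fp^+\otimes\fp^-,\cF_1),\qquad\varphi_{KM}(P^+(e)\otimes P^-(e'))=z_1(e)z_1(e').
$$
Its $r$-fold exterior product takes values in $\cF_r=\cF_1^{\otimes r}$, and (\ref{eq:hw}) gives
\begin{equation}\label{eq:Delta}
\varphi_{KM}^{\wedge r}(v_r)=\pm\Delta^2,\qquad\Delta=\det\big(z_i(e_b)\big)_{1\le b,i\le r}.
\end{equation}
The next proposition is a variant of the archimedean step in \cite{BMM1}. We give a direct proof which uses only the connected group $\KK$.

\begin{proposition}\label{prop3.2}
Let $0\le j\le r$, and let $\cM\subset\cF_j$ be a subspace stable under $\fh$, $\KK$ and $\fsp$. Assume that $\cM$ contains all $\KK$-isotypic components with $\SO(n)$-highest weight $(2^{r-1},1,0,\dots,0)$. If $j=r$, assume also that $\Delta^2\in\cM$. Then $\cM$ contains the $\mu_r$-isotypic component of $\cF_j$.
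\end{proposition}

\begin{proof}
Every polynomial in $z_1,\dots,z_j$ is a sum of harmonic polynomials multiplied by polynomials in the $(z_i,z_l)$. Since $j<n/2$, the harmonic polynomials decompose under $\SO(n)\times\GL_j$ as $\bigoplus_\lambda[\lambda]\otimes S_\lambda(\C^j)$. Here $\lambda$ runs over the partitions with at most $j$ parts, and $[\lambda]$ is irreducible of highest weight $\lambda$. So $\mu_r$ does not occur if $j<r$, and we may assume $j=r$.

For $\lambda=(2^r)$ the space $S_\lambda(\C^r)$ is a line. Hence the highest weight vectors of type $\mu_r$ are spanned by the products $\Delta^2m$, where $m$ is a monomial in the polynomials (\ref{eq:quadrics}) and in
$$
E_{il}=y_i^+y_l^--y_i^-y_l^+ .
$$
A product of two $E$'s is invariant under $\mathrm O(2)$, so it is a polynomial in (\ref{eq:quadrics}). Thus we may assume that $m$ has at most one factor $E_{il}$.

We prove $\Delta^2m\in\cM$ by induction on the degree. If $m=Qm_1$ with $Q$ in (\ref{eq:quadrics}), then
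$$
\Delta^2m=(Q+Q')(\Delta^2m_1)-Q'(\Delta^2m_1).
$$
Both $\Delta^2m_1$ and $Q'(\Delta^2m_1)$ lie in the highest weight space of type $\mu_r$ and have smaller degree. So they lie in $\cM$, and therefore so does $\Delta^2m$. The case $m=1$ holds by assumption.

It remains to treat $m=E_{il}$. Let $\Delta_i$ be the cofactor of $z_i(e_r)$ in $\Delta$. Then $\Delta\Delta_i$ is a highest weight vector of weight $(2^{r-1},1,0,\dots,0)$, so $\Delta\Delta_iy_l^\mp\in\cM$. Apply $P^\pm(e_r)$ to these two elements. The second sum in (\ref{eq:P}) acts by zero, because $(e_r,e_b)=0$ for $b\le r$. Subtracting the normalized results gives
\begin{equation}\label{eq:sum}
\Delta\sum_t\Delta_i\,z_t(e_r)\,E_{tl}\in\cM .
\end{equation}
The space $\cM$ is stable under the subgroup $\SL_r\subset\SO(n,\C)$ acting on $e_1,\dots,e_r$. This group fixes $\Delta$ and $E_{tl}$. By cofactor expansion, the projection of $\Delta_iz_t(e_r)$ to its invariants is $\delta_{it}\Delta/r$. Projecting (\ref{eq:sum}) gives $\Delta^2E_{il}\in\cM$.
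\end{proof}

\subsection{The global criterion}
For $\varphi_f\in S(\XX(\A_f))$, the theta series $\theta(\cdot,\varphi_{KM}\otimes\varphi_f)$ is a closed $(1,1)$-form. We write $\Theta(\varphi_f)\in\cH^{1,1}(H)$ for its class.

\begin{definition}
For $\cH=\cH(G)$ or $\cH(H)$, let $\cD\subset\cH$ be the subalgebra generated by $\cH^0$, by $L$, and by all the $\Theta(\varphi_f)$. Let $\cD^r\subset\cH^{r,r}$ be its part of degree $2r$.
\end{definition}

\begin{lemma}\label{lem:virtual}
If $\cD^r=\cH^{r,r}$, then $H^{r,r}(X)$ is virtually generated by divisors for every compact quotient $X$ which is covered by a component of the corresponding tower.
\end{lemma}

\begin{proof}
Pull back a basis of $H^{r,r}(X)$ to that component, and extend it by zero to the other components. At some deeper level, these finitely many classes are sums of products of $r$ classes of degree $2$. Restrict to a component lying over $X$, and apply Lemma \ref{lem:VZ}(1).
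\end{proof}

\begin{proposition}\label{prop3.5}
Suppose that $\cD^{r-1}=\cH^{r-1,r-1}$ and $\cD^r\ne\cH^{r,r}$. Then there is an irreducible space $\pi\subset\cA_r$ of automorphic forms, on $G$ or on $H$ according to the choice of $\cH$, with the following property. For every Hecke character $\chi$ of finite order such that $\pi\otimes\chi$ has trivial central character, $L^S(s,\pi\otimes\chi)$ has no pole at a real point $s\ge n/2-r+1$.
\end{proposition}

\begin{proof}
Let $\cN$ be the orthogonal complement of $\cD^r$ in $\cH^{r,r}$ for the $L^2$ product of harmonic forms. The subspace $\cD^r$ is $G(\A_f)$-stable and $\cH^{r,r}$ is admissible, so $\cN\ne0$. Since $\cD^r\supset L\cH^{r-1,r-1}$, the classes in $\cN$ are primitive.

The space $\cD^r$ is stable under multiplication by $\cH^0$. It is also stable under the other component of $\mathrm S(\mathrm O(n)\times\mathrm O(2))$, which preserves $L$ and $\varphi_{KM}$ up to sign. So $\cN$ has both these properties. By Lemma \ref{lem:VZ}(2), the subspace
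$$
A_r\otimes\cN\subset A_r\otimes\Hom_\KK(\mu_r,\cA_r)=\cA_r
$$
is a nonzero subrepresentation of the space of automorphic forms. It is stable under multiplication by automorphic characters of finite order. Let $\pi$ be an irreducible subspace of it.

Let $\pi'\subset A_r\otimes\cN$ be any irreducible subspace with trivial central character. We claim that
\begin{equation}\label{eq:vanish}
I(\varphi,f)=0\qquad\text{for all }0\le j\le r,\quad\varphi\in S(\XX(\A)^j),\quad f\in\pi'.
\end{equation}
This proves the proposition. Indeed, a pole at $s_0\ge N/2-r$ has $j\le r$ in Theorem \ref{theo:pole}, which contradicts (\ref{eq:vanish}) for $\pi'=\xi\cdot(\pi\otimes\chi)$.

To prove the claim, put
$$
\cM=\{p\in\cF_j:\ I(p\otimes\varphi_f,f)=0\text{ for all }\varphi_f\in S(\XX(\A_f)^j),\ f\in\pi'\}.
$$
We check the assumptions of Proposition \ref{prop3.2}. By invariance of $I$, the space $\cM$ is stable under $\fh$ and $\KK$, and it contains every $\KK$-type which does not occur in $A_r$. By Lemma \ref{lem:VZ}(2), this includes the types of highest weight $(2^{r-1},1,0,\dots,0)$.

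Let $p\in\cM$. Since $\theta$ is $G_j'(F)$-invariant and $\varphi_f$ is arbitrary, we have $I(\omega(g)p\otimes\varphi_f,f)=0$ whenever $g$ lies over the image of $G_j'(F)$ in $G_j'(F_\infty)$. This image is dense by real approximation, so the vanishing holds for all $g$. Differentiating shows that $\cM$ is $\fsp$-stable.

Now let $j=r$. Let $\eta\in\Hom_\KK(\mu_r,\pi')\subset\cN$ and $\varphi_f=\varphi_1\otimes\dots\otimes\varphi_r$. By (\ref{eq:product}), the closed form $\theta(\cdot,\varphi_{KM}^{\wedge r}\otimes\varphi_f)$ represents the class
$$
\Theta(\varphi_1)\cup\dots\cup\Theta(\varphi_r)\in\cD^r.
$$
The harmonic form $\eta$ is orthogonal to exact forms and to $\cD^r$, so it is orthogonal to this form. By Schur's lemma and (\ref{eq:Delta}), their inner product is a nonzero multiple of $I(\Delta^2\otimes\varphi_f,\eta(v_r))$, which therefore vanishes. Pure tensors span $S(\XX(\A_f)^r)$. By $\KK$-invariance, $I(\Delta^2\otimes\varphi_f,f)$ depends only on the projection of $f$ to the highest weight space of type $\mu_r$, and this space consists of the vectors $\eta(v_r)$. Hence $\Delta^2\in\cM$.

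By Proposition \ref{prop3.2}, $\cM$ contains the $\mu_r$-isotypic component of $\cF_j$. So $I(p\otimes\varphi_f,f)=0$ for all $p\in\cF_j$ and all $f\in\pi'$ of type $\mu_r$. Such $f$ generate $\pi'$ under $\fh$, so the same holds for every $f\in\pi'$. Finally $I$ is continuous and $\cF_j$ is dense, which gives (\ref{eq:vanish}).
\end{proof}

\section{Spin groups, Frobenius eigenvalues, and arbitrary compact quotients}\label{sect:spin}

We first translate the hard Lefschetz theorem into a statement about Satake parameters. For $1\le r<n/2$ put
$$
a=\frac n2-r,\qquad k=2a+1=n+1-2r .
$$
For an irreducible $\pi\subset\cA_r$, let $R=R^{2r}(\pi)(r)$ be the Tate twist. It is nonzero by Lemma \ref{lem:VZ}(2).

\begin{lemma}\label{lem:string}
For almost all $v$, every Frobenius eigenvalue $\epsilon$ on $R$ satisfies $|\epsilon|=1$ and $\epsilon[k]\subset c(\pi_v)$.
\end{lemma}

\begin{proof}
The first assertion is Deligne's purity theorem for the smooth projective variety $X_K$. The class $L$ is $G(\A_f)$-invariant and defined over $F$. By hard Lefschetz, $L^i$ therefore gives a Galois equivariant injection
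$$
R^{2r}(\pi)(-i)\hookrightarrow R^{2r+2i}(\pi),\qquad0\le i\le n-2r.
$$
So $\epsilon q^{r+i}$ is an eigenvalue on $R^{2r+2i}(\pi)$. Theorem \ref{theo:ES} gives $\epsilon q^{i-a}\in c(\pi_v)$ for $0\le i\le2a$.
\end{proof}

\begin{proposition}\label{prop4.2}
Let $4r<n$, and let $\pi\subset\cA_r$ be an irreducible space of automorphic forms on $G$. Then there is a Hecke character $\chi$ of finite order such that $\pi\otimes\chi$ has trivial central character and $L^S(s,\pi\otimes\chi)$ has a pole at a real point $s_0\ge a+1$.
\end{proposition}

\begin{proof}
The assumption says that $2k>N$ and $a>r$. Strings $\epsilon[k]$ with different $\epsilon$ of absolute value one are disjoint, so $c(\pi_v)$ contains at most one of them. By Lemma \ref{lem:string}, almost every Frobenius element has a single eigenvalue $\epsilon_v$ on $R$. By (\ref{eq:dual}),
\begin{equation}\label{eq:square}
\epsilon_v^2=\omega_\pi(\varpi_v).
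\end{equation}

Let $R_0$ be an irreducible constituent of $R$. Having a single eigenvalue is a Zariski closed condition. By Chebotarev's theorem it holds on the whole Zariski closure of the Galois image in $\GL(R_0)$. The image of this reductive group in $\mathrm{PGL}(R_0)$ consists of unipotent elements, so it is trivial. Thus $R_0$ is a character $\epsilon$, and (\ref{eq:square}) shows that it has finite order. View it as a Hecke character, and replace $\pi$ by $\pi\otimes\epsilon^{-1}$. Then $\pi$ has trivial central character, and $1[k]\subset c(\pi_v)$ for $v\notin S$.

Proposition \ref{prop3.1} now gives $L^S(s,\pi)=Z_1(s)Z_2(s)$, where
$$
Z_1(s)=\prod_{v\notin S}\ \prod_{\alpha\in1[d_v]}(1-\alpha q_v^{-s})^{-1},\qquad
Z_2(s)=\prod_{v\notin S}\ \prod_{\alpha\in c_v'}(1-\alpha q_v^{-s})^{-1}.
$$
The product $Z_2$ converges absolutely for $\operatorname{Re}s>r+1$, so it is holomorphic and nonzero there. Hence $Z_1$ is meromorphic in that half plane.

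The Dirichlet series $Z_1(s)$ is $\zeta_F^S(s-a)$ times a series with nonnegative coefficients and leading coefficient $1$. Since $d_v\le N$, its abscissa of convergence $s_0$ is finite, and $s_0\ge a+1>r+1$. By Landau's theorem $Z_1$ is singular at $s_0$, so it has a pole there. So does $L^S(s,\pi)$.
\end{proof}

\begin{theorem}\label{theo4.3}
If $4r<n$, then $\cH^{r,r}(G)=\cD^r$.
\end{theorem}

\begin{proof}
This is clear for $r=0$. For the smallest $r$ at which it failed, Propositions \ref{prop3.5} and \ref{prop4.2} would contradict each other.
\end{proof}

{\bf Proof of Theorem \ref{theo1.1}}: By Lemma \ref{lem:VZ}(1), it remains to treat $H^{r,r}(X)$ with $r\ge2$ and $4r<n$. In particular $n\ge9$. We may replace $\Gamma$ by a subgroup of finite index.

The group $\SO_0(n,2)$ has real rank $2$. By the arithmeticity theorem of Margulis \cite{Ma}, there are a totally real field $F$ and an absolutely almost simple, simply connected group $G_1/F$ such that $\Gamma$ is commensurable with the image of $G_1(\mathcal O_F)$. The group $G_1$ is $\Spin(n,2)$ at one real place and compact at the others. It is anisotropic because $X$ is compact.

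As $N>8$, triality does not occur. So $G_1$ is the spin group of a central simple algebra of degree $N$ with an orthogonal involution, and over a number field this algebra has index at most $2$ \cite[Chapter 2]{PlR}. It is split at all real places, because $\Spin^*(N)$ is neither compact nor isomorphic to $\Spin(n,2)$. Thus $G_1=\Spin(V)$ with $V$ of type (I) or (II).

The group $G_1$ has the congruence subgroup property. Indeed, for these types $G_1(F)$ is projectively simple, and the congruence kernel is central when the real rank is at least $2$; see \cite[Chapter 9]{PlR}. The congruence kernel is then dual to the metaplectic kernel. The latter is trivial by \cite{PrR}, since $\Spin(n,2)$ is not topologically simply connected. So $\Gamma$ contains the image of a congruence subgroup $\Gamma_1$ of $\Spin(V)$.

By Chevalley's theorem on congruence subgroups of $\mathcal O_F^\times$, if $K$ is small enough and $\gamma\in G(F)\cap K$, then $\nu(\gamma)=u^2$ for a unit $u$ congruent to $1$ modulo any prescribed ideal. For suitable $K$ we therefore have $u^{-1}\gamma\in\Gamma_1$. As $u$ acts trivially on $\DD$, the neutral component of $X_K$ covers $X$. Theorem \ref{theo4.3} and Lemma \ref{lem:virtual} complete the proof. \qed

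\section{Orthogonal groups and congruence quotients}\label{sect:orthogonal}

For $r\ge n/4$ there can be room for two strings of length $k$. To deal with this we use the following theorem of Shin \cite{Sh}, which applies to all inner forms and so covers case (II). It rests on Arthur's work \cite{Ar}, completed in \cite{AGIKMS}, and on the weighted fundamental lemma, whose remaining cases are proved in the preprint \cite{HD}.

\begin{theorem}[Weak transfer]\label{theo:transfer}
Let $\pi$ be a discrete automorphic representation of $H(\A)$. There are unitary cuspidal representations $\sigma_i$ of $\GL_{m_i}(\A)$ and integers $d_i\ge1$ such that, for almost all $v$,
\begin{equation}\label{eq:transfer}
c(\pi_v)=\bigsqcup_i\ \bigsqcup_{\alpha\in c(\sigma_{i,v})}\alpha[d_i].
\end{equation}
At each real place, the infinitesimal character of $\pi$, in the standard representation of the dual group, is the multiset of the numbers $w+b$. Here, for each $i$, the number $w$ runs over the infinitesimal character of $\sigma_i$, and $b=\frac{d_i-1}2,\frac{d_i-3}2,\dots,-\frac{d_i-1}2$.
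\end{theorem}

\begin{proposition}\label{prop5.2}
Let $3r\le n$, and let $\pi\subset\cA_r$ be an irreducible space of automorphic forms on $H$. Then there is a Hecke character $\chi$ with $\chi^2=1$ such that $L^S(s,\pi\otimes\chi)$ has a pole at a real point $s_0\ge a+1$.
\end{proposition}

\begin{proof}
The assumption gives $3k>N$, $k>r$ and $k\ge3$. At every real place, $\pi$ has the infinitesimal character of the trivial representation. So
\begin{equation}\label{eq:regular}
\text{all the numbers $w+b$ lie in $\tfrac n2+\Z$, and the nonzero ones are distinct.}
\end{equation}
If $m_i=1$, then $w$ is purely imaginary and also real, so $w=0$. It follows from (\ref{eq:regular}) that at most one index has $m_i=1$ and $d_i>1$.

Let $J$ be the set of indices with $d_i\ge k$ and $d_i\equiv k\pmod2$. Let $\epsilon$ be a Frobenius eigenvalue on $R$ at a place $v\notin S$. By Lemma \ref{lem:string} and (\ref{eq:transfer}), we have $\epsilon q^a=\alpha q^b$ for some $i$, some $\alpha\in c(\sigma_{i,v})$ and some $b$ as above. The bound $q^{-1/2}<|\alpha|<q^{1/2}$ of \cite{JS2} forces $a=b$. Therefore
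\begin{equation}\label{eq:eigen}
\epsilon\in c(\sigma_{i,v})\quad\text{for some }i\in J .
\end{equation}
In particular $J$ is not empty. Since $3k>N$, we have $\sum_{i\in J}m_i\le2$, and we have just excluded two characters. So $J$ has one element, say $J=\{1\}$, and $m_1\le2$. By (\ref{eq:dual}) and strong multiplicity one \cite{JS2}, the family $(\sigma_i,d_i)$ is stable under taking contragredients. Hence $\sigma_1$ is self-dual.

Suppose that $m_1=2$. At each real place, the infinitesimal character of $\sigma_1$ is $\{w,-w\}$, and (\ref{eq:regular}) shows that $w$ is a nonzero integer. A generic unitary representation of $\GL_2(\R)$ with this infinitesimal character is a discrete series of odd weight $2|w|+1$. So the central character of $\sigma_1$ is nontrivial. Being self-dual, $\sigma_1$ is then induced from an algebraic Hecke character of a CM extension of $F$. It thus has an $\ell$-adic Galois representation $\rho$, with Frobenius eigenvalues $c(\sigma_{1,v})$, all of whose Hodge--Tate weights are nonzero.

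Consider the Zariski closure of the Galois image in $\GL(R)\times\GL(\rho)$. By (\ref{eq:eigen}) and Chebotarev's theorem, for each $(g,g')$ in this group the characteristic polynomial of $g'$, evaluated at $g$, is nilpotent. After extension of scalars to $\C_\ell$, the Hodge--Tate cocharacters take values in this group. So every Hodge--Tate weight of $R$ is a weight of $\rho$, and is nonzero. On the other hand, $\pi_f$ occurs in $\cH^{r,r}$. By the Hodge--Tate decomposition \cite{Fa}, $R$ has the weight $0$ at the embedding $F\to\overline\Q_\ell$ corresponding to $\tau$. This is a contradiction.

So $\sigma_1$ is a character $\chi$ with $\chi^2=1$. Put $s_0=(d_1+1)/2\ge a+1$. If $i\ne1$ and $m_i=1$, then $d_i=1$. If $m_i\ge2$, then $2d_i\le N-k=2r+1$, so $d_i\le r<d_1$. Hence in the product
$$
L^S(s,\pi\otimes\chi)=\prod_i\prod_bL^S(s+b,\sigma_i\otimes\chi)
$$
every argument is at least $1$ when $s=s_0$. No factor vanishes there \cite{JS1,JS2}, and the factor $\zeta_F^S(s-\frac{d_1-1}2)$ has a pole.
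\end{proof}

{\bf Proof of Theorem \ref{theo1.2}}: Propositions \ref{prop3.5} and \ref{prop5.2} show, by induction on $r$, that $\cH^{r,r}(H)=\cD^r$ for $3r\le n$. Since $\Gamma$ is a congruence subgroup of $H(F)$, the variety $X$ is covered by a component of the tower for $H$. Now apply Lemma \ref{lem:virtual}. \qed

\medskip

{\bf Proof of Corollary \ref{cor1.3}}: By Theorems \ref{theo1.1} and \ref{theo1.2}, algebraic classes span $H^{r,r}(X)$ over $\C$. Multiplying by $L^{n-2r}$ gives the same for $H^{n-r,n-r}(X)$. Let $p=r$ or $n-r$. Algebraic classes are rational, so a rational class of type $(p,p)$ is a rational combination of them. This is the Hodge conjecture.

Let $X_0$ be a model of $X$ over a number field. Every cycle on $X$ specializes to a cycle over $\overline\Q$ with the same class. So algebraic classes span a subspace of dimension $h^{p,p}(X)$ in $H^{2p}(X_{0,\overline\Q},\Q_\ell(p))$, for every prime $\ell$. By the Hodge--Tate decomposition \cite{Fa}, the classes fixed by an open subgroup of the Galois group form a space of dimension at most $h^{p,p}(X)$. The two spaces therefore coincide. Averaging over Galois conjugates gives the Tate conjecture for $X_0$. \qed

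\end{document}
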